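\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{mainA}{Theorem~\ref{thrm:main}}
\newtheorem*{mainB}{Theorem~\ref{thrm:torsion_free}}
\newtheorem*{mainC}{Theorem~\ref{thrm:manifold}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\rips}{\mathcal{VR}}
\newcommand{\Kz}{\widetilde{K}_0}
\newcommand{\EG}{\underline{E}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\VF}{\mathrm{VF}}
\DeclareMathOperator{\Ind}{Ind}
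\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Cone}{Cone}
\numberwithin{equation}{section}

\begin{document}

\title[Vietoris--Rips complexes and the finiteness obstruction]{Contractible Vietoris--Rips complexes and Wall's finiteness obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a torsion-free group with a contractible Vietoris--Rips complex, together with a finite index overgroup that has no geometric action on any contractible CW complex. Thus groups of type $\VF$ need not be of type $\F_*$, and neither type $\F_*$ nor the existence of a contractible Vietoris--Rips complex is a quasi-isometry invariant. The examples come from a twisted form of the Bestvina--Brady construction, which realizes prescribed projective classes as finiteness obstructions of groups. As a first application, we show that type $\F$ is a quasi-isometry invariant among groups of finite cohomological dimension if and only if all finitely presented groups of type $\FP$ are of type $\F$, if and only if $\Kz(\Z Q)=0$ for all $Q$ of type $\F$. As a second application, we find a properly discontinuous cocompact group of homeomorphisms of $\R^{12}$ that is not of type $\F_*$.
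\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

Let $G$ be a group with the word metric of a finite generating set. The finite subsets of $G$ of diameter at most $t$ are the simplices of the Vietoris--Rips complex $\rips_t(G)$. For $t<\infty$ the action of $G$ on this complex is geometric, meaning proper and cocompact. So if some such $\rips_t(G)$ is contractible then $G$ is of \emph{type $\F_*$}, that is, it acts geometrically on a contractible CW complex. For torsion-free groups, type $\F_*$ is the same as \emph{type $\F$}, the existence of a finite classifying space.

Rips showed that hyperbolic groups have contractible Vietoris--Rips complexes. Zaremsky \cite{zaremsky22} found Morse theoretic criteria for contractibility, and deduced that asymptotically $\mathrm{CAT}(0)$ groups are of type $\F_*$. For more recent work on the Vietoris--Rips complexes of groups see \cite{virk25,li26,hulbert26,decker26}.

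The finiteness properties $\F_n$ can be read off from the filtration $\{\rips_t(G)\}_t$ \cite[Lemma~6.3]{zaremsky22}, and they are quasi-isometry invariants \cite{alonso94}. For type $\F_*$ the criteria in \cite{zaremsky22} are only sufficient. This leaves the basic question of whether type $\F_*$ is determined by large scale geometry at all.

The first case to consider is a group of \emph{type $\VF$}, meaning one with a finite index subgroup of type $\F$. Serre \cite{serre71} proved that such a group acts properly on a finite dimensional contractible complex, but his construction loses cocompactness. Questions about how far it can be improved go back to Brown \cite{brown79}, and variants of type $\F$ for groups with torsion are discussed in \cite{guilbault19}. Leary and Nucinkis \cite{leary03} found groups of type $\VF$ whose classifying space for proper actions $\EG G$ has no model of finite type. Those groups are nonetheless of type $\F_*$, since they act geometrically on contractible Bestvina--Brady level sets. As far as we know, it has remained open whether type $\VF$ implies type $\F_*$. Our main result shows that it does not.

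\begin{mainA}
Let $q$ be a prime power such that $\Z[e^{2\pi i/q}]$ is not a principal ideal domain, for instance $q=23$ or $q=64$. There is a torsion-free group $H$, with a finite generating set for which $\rips_1(H)$ is contractible and of dimension at most $3$, and a semidirect product $H\rtimes\Z/q$ that has no geometric action on any acyclic CW complex.
\end{mainA}

It follows that type $\F_*$ and the existence of a contractible Vietoris--Rips complex are not quasi-isometry invariants. In fact they do not even pass to overgroups of index two (Corollary~\ref{cor:qi}). We also find groups $G$ for which $\EG G$ is finitely dominated but has no cocompact model, and we show that type $\F_*$ does not pass from $G\times\Z$ to $G$ (Proposition~\ref{prop:proper}).

The obstruction is an ideal class, the one that Swan \cite{swan69} used for Steenrod's problem on equivariant Moore spaces. The difficulty is to make it non-zero on an \emph{aspherical} space. We do this with a variation on the groups of Bestvina and Brady \cite{bestvina97}, in which the defining flag complex $L$ is an infinite cyclic cover. The resulting group has a classifying space consisting of a finite complex and a single cone on $L$, so it inherits the finiteness obstruction of $L$. This gives a version for groups of Wall's realization theorem \cite{wall65}; see Theorem~\ref{thrm:realization}.

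The construction also applies to torsion-free groups. It is a well known conjecture that $\Kz(\Z Q)=0$ for torsion-free $Q$. By Wall's work this would imply that finitely presented groups of type $\FP$ are of type $\F$, which is the finitely presented case of a question of Serre \cite{serre71}. We prove a converse, and relate both problems to large scale geometry.

\begin{mainB}
The following are equivalent.
\begin{enumerate}
\item $\Kz(\Z Q)=0$ for every group $Q$ of type $\F$.
\item Every finitely presented group of type $\FP$ is of type $\F$.
\item Every finitely generated group of finite cohomological dimension that is quasi-isometric to a group of type $\F$ is of type $\F$.
\end{enumerate}
\end{mainB}

We do not decide whether these three statements are true.

Finally, one might expect a group to be of type $\F_*$ once it acts properly and cocompactly on a good enough contractible space. For torsion-free groups acting on absolute retracts this follows from West's theorem \cite{west77}. With torsion it fails even for euclidean space.

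\begin{mainC}
There is a group acting properly discontinuously and cocompactly by homeomorphisms on $\R^{12}$ that is not of type $\F_*$. It contains the fundamental group of a closed aspherical manifold with index $23$.
\end{mainC}

Actions on compact manifolds with non-zero equivariant finiteness obstruction appear in work of Quinn \cite{quinn82}. Finite extensions of aspherical manifold groups that lack various kinds of manifold models were found by Davis--Leary \cite{davis03} and Block--Weinberger \cite{block08}. In our example the action on a manifold exists, and what is ruled out is every cocompact contractible complex.

\medskip

Section~\ref{sec:obstructions} sets up the obstructions, Section~\ref{sec:twisted} contains the construction, and Section~\ref{sec:rips} proves the main result. Readers interested only in Vietoris--Rips complexes and type $\F_*$ can stop there. The applications in Sections~\ref{sec:torsion_free} and~\ref{sec:manifolds} are independent of each other, and only the second uses manifold topology.

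\section{Finiteness obstructions}\label{sec:obstructions}

Actions on CW complexes are always assumed to permute the open cells. Such an action is \emph{geometric} if cell stabilizers are finite and there are finitely many orbits of cells. We say \emph{$G$-CW complex} when each cell stabilizer fixes its cell pointwise. Homology has integer coefficients.

Write $\Kz(\Z G)$ for the Grothendieck group of finitely generated projective $\Z G$-modules, modulo the free ones. A projective module has class $0$ precisely when it is stably free.

\begin{definition}[Euler class]
A chain complex of $\Z G$-modules is \emph{perfect} if it is quasi-isomorphic to a bounded complex $P_*$ of finitely generated projective modules. Its \emph{Euler class} is then $\chi=\sum(-1)^i[P_i]\in\Kz(\Z G)$. We view a module as a complex in degree $0$. The group $G$ is of \emph{type $\FP$} if the trivial module $\Z$ is perfect, and in this case we write $\omega(G)=\chi(\Z)$.
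\end{definition}

If two terms in a short exact sequence of complexes are perfect then so is the third, and $\chi$ is additive. For $Q\le G$, induction $\Ind=\Z G\otimes_{\Z Q}-$ preserves perfect complexes and commutes with $\chi$. If $Q$ is a retract of $G$, then $\Ind\colon\Kz(\Z Q)\to\Kz(\Z G)$ is injective, since the retraction provides a left inverse.

\begin{cit}[\cite{wall65,mather65}]\label{cit:wall}
Let $Z$ be a connected CW complex with finitely presented fundamental group, whose universal cover has perfect cellular chain complex. Then $Z\times S^1$ is homotopy equivalent to a finite complex. The space $Z$ itself is homotopy equivalent to a finite complex if and only if the Euler class of this chain complex is $0$.
\end{cit}

In particular, if $G$ is finitely presented and of type $\FP$, then $G\times\Z$ is of type $\F$, and $G$ is of type $\F$ if and only if $\omega(G)=0$.

\subsection{Swan's invariant}

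To rule out type $\F_*$ we need an invariant that ignores cells with arbitrary finite stabilizers. The material in this subsection is essentially from \cite{swan69}.

Let $q>1$ be a power of a prime $p$, let $Q=\Z/q$, and set $\zeta=e^{2\pi i/q}$ and $R=\Z[\zeta,1/p]$. Send a generator of $Q$ to $\zeta$. The ring $\Z[1/p]Q$ is a finite product of Dedekind domains, one of which is $R$, so $R$ is flat over $\Z Q$. The only prime of $\Z[\zeta]$ over $p$ is the principal ideal $(1-\zeta)$, so the ideal class groups $\Cl(R)$ and $\Cl(\Z[\zeta])$ agree. We write them additively.

Since $R$ is a Dedekind domain, the determinant defines a homomorphism from the Grothendieck group of all finitely generated $R$-modules to $\Cl(R)$. It sends each non-zero ideal to its class.

\begin{definition}[Swan's invariant]
For a finitely generated $\Z Q$-module $M$, let $\sw(M)\in\Cl(R)$ be the determinant of $R\otimes_{\Z Q}M$. If $Q$ acts on a space or pair $Z$ with finitely generated total homology, let
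\[
\sw(Z)=\sum_i(-1)^i\sw(H_i(Z)).
\]
Given an extension $1\to H\to G\to Q\to1$, define $\sw(H)$ in the same way, using the conjugation action of $Q$ on $H_*(H)$.
\end{definition}

By flatness, $\sw$ is additive on short exact sequences. Hence it can be computed from any bounded chain complex of finitely generated modules in place of its homology, and $\sw(Z)=\sw(Z')+\sw(Z,Z')$ for pairs.

\begin{observation}\label{obs:vanishing}
We have $\sw(M)=0$ if $M$ is induced from an action of a subgroup of $Q$ on $\Z$, if $Q$ acts trivially on $M$, or if $M$ is induced from the trivial subgroup. In particular $\sw(Z)=0$ for every action of $Q$ on a finite CW complex $Z$.
\end{observation}

\begin{proof}
In the first case $R\otimes M=R/(\eta-\varepsilon)$, where $\eta$ and $\varepsilon=\pm1$ are the $q$th roots of unity by which a generator of the subgroup acts on $R$ and on $\Z$. The element $\eta-\varepsilon$ is zero or divides $p$, so $R\otimes M$ is $R$ or $0$. The other two cases follow from the first by resolving a finitely generated abelian group by free ones. The cellular chain modules of $Z$ are finite sums of modules of the first kind.
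\end{proof}

\begin{proposition}[Class Criterion]\label{prop:class}
Let $1\to H\to G\to Q\to1$ be an extension with $H$ torsion-free. If $G$ acts geometrically on an acyclic CW complex $X$, then $\sw(H)=0$.
\end{proposition}

\begin{proof}
Cell stabilizers are finite, so $H$ permutes the cells freely. Thus $C_*(X)$ is a resolution of $\Z$ by $\Z G$-modules that are free over $\Z H$. Its complex of $H$-coinvariants therefore computes $H_*(H)$ as a $Q$-module. This complex is a finite sum, over the $G$-orbits of cells, of modules induced from actions of subgroups of $Q$ on $\Z$. Now apply Observation~\ref{obs:vanishing}.
\end{proof}

\begin{lemma}\label{lem:projective}
Every element of $\Cl(R)$ is $\sw(P)$ for some finitely generated projective $\Z Q$-module $P$.
\end{lemma}

\begin{proof}
Represent the class by an ideal $\mathfrak a\subseteq\Z[\zeta]$ prime to $p$, and let $P$ be the kernel of $\Z Q\to\Z[\zeta]/\mathfrak a$. Then $R\otimes P=\mathfrak aR$. Projectivity can be checked after localizing at each rational prime $\ell$. For $\ell=p$ the module $P$ becomes the whole ring. For $\ell\ne p$ it becomes an ideal in a product of Dedekind domains, so it is again projective.
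\end{proof}

\begin{example}\label{ex:23}
Let $q=23$. The field $\Q(\sqrt{-23})$ has class number $3$, and in its ring of integers $(2)=\mathfrak p\overline{\mathfrak p}$. The ideal $\mathfrak p$ is not principal, because $x^2+xy+6y^2$ does not represent $2$. The field $\Q(\zeta)$ has degree $11$ over $\Q(\sqrt{-23})$. So $\mathfrak a=\mathfrak p\Z[\zeta]$ has the non-principal relative norm $\mathfrak p^{11}$, and $[\mathfrak a]$ has order $3$. Also $\mathfrak a$ is prime, since $2$ has order $11$ modulo $23$.

Let $P$ be the module built from $\mathfrak a$ in Lemma~\ref{lem:projective}, and let $P^*=\operatorname{Hom}_\Z(P,\Z)$ with the contragredient action. Dualizing $P\subseteq\Z Q$ gives an exact sequence
\[
0\to\Z Q\to P^*\to\Z[\zeta]/\overline{\mathfrak a}\to0.
\]
Hence $\sw(P^*)=-[\overline{\mathfrak a}]=[\mathfrak a]=\sw(P)$. We will need this in Section~\ref{sec:manifolds}.
\end{example}

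\section{Twisted Bestvina--Brady groups}\label{sec:twisted}

In this section $Q$ is any finitely presented group, and $\langle z\rangle$ is an infinite cyclic group. For a flag complex $L$, the right-angled Artin group $A_L$ is generated by the vertices of $L$, with the relations that adjacent vertices commute.

\begin{definition}[Twisted Bestvina--Brady group]\label{def:twisted}
Let $L$ be a non-empty flag complex with a free, cocompact, simplicial action of $Q\times\langle z\rangle$. Set
\[
\Lambda=A_L\rtimes(Q\times\langle z\rangle).
\]
Let $\phi\colon\Lambda\to\Z$ send $z$ and all the vertices of $L$ to $1$, and send $Q$ to $0$. We define
\[
G_L=\ker\phi\qquad\text{and}\qquad K_L=G_L\cap(A_L\rtimes\langle z\rangle),
\]
so that $G_L=K_L\rtimes Q$.
\end{definition}

The group $\Lambda$ is a graph-wreath product in the sense of \cite{kropholler16}. Extending a Bestvina--Brady group by symmetries of $L$ is the method of \cite{leary03}. What is different here is that $\phi$ does not vanish on the symmetry $z$.

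For a simplex $\sigma$ of $L$, possibly empty, let $A_\sigma$ be the free abelian group generated by its vertices. The \emph{coset complex} $B$ is the geometric realization of the poset of all cosets $aA_\sigma$, for $a\in A_L$, ordered by inclusion. The group $\Lambda$ acts on $B$ by $(b,\gamma)\cdot aA_\sigma=b\gamma(a)A_{\gamma\sigma}$. The use of this complex to study kernels of characters is due to Meier, Meinert and VanWyk \cite{meier98}.

\begin{cit}[\cite{charney95}]\label{cit:coset}
For every flag complex $L$, the coset complex $B$ is contractible.
\end{cit}

This is usually stated for finite $L$, where $B$ is the modified Deligne complex. The general case follows by taking the directed union over the finite full subcomplexes of $L$.

Call the cosets of $A_\emptyset=\{1\}$ the \emph{cone points} of $B$. Let $B_+$ be the full subcomplex spanned by all the other vertices.

\begin{lemma}\label{lem:orbits}
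Write $G=G_L$.
\begin{enumerate}
\item The action of $G$ on $B_+$ has finitely many orbits of simplices. The stabilizer of a $j$-simplex fixes it pointwise and is free abelian of rank at most $\dim L-j$.
\item The complex $B$ is obtained from $B_+$ by attaching $G\times_Q\Cone(L)$ along $G\times_QL$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $j$-simplex of $B_+$ is a chain $aA_{\sigma_0}<\dots<aA_{\sigma_j}$ with $\emptyset\ne\sigma_0\subsetneq\dots\subsetneq\sigma_j$. There are finitely many $\Lambda$-orbits of such chains, by cocompactness of $L$. Since $Q\times\langle z\rangle$ acts freely on $L$, the stabilizer of the chain in $\Lambda$ is $aA_{\sigma_0}a^{-1}$.

This stabilizer maps onto $\Z$ under $\phi$. Hence the $\Lambda$-orbit of the chain is a single $G$-orbit, and the stabilizer in $G$ is free abelian of rank $\dim\sigma_0\le\dim L-j$. This proves (1).

The cone points form one $\Lambda$-orbit, and no two are adjacent. The stabilizer of the cone point $\{1\}$ is $Q\times\langle z\rangle$, which also maps onto $\Z$. So the cone points form one $G$-orbit, and the stabilizer of $\{1\}$ in $G$ is $Q$. The link of $\{1\}$ is spanned by the $A_\sigma$ with $\sigma\ne\emptyset$, so it is the barycentric subdivision of $L$. This proves (2).
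\end{proof}

\begin{remark}
For an ordinary Bestvina--Brady group there is one orbit of cone points at each integer height. Any topology in $L$ is then repeated infinitely often, and this destroys finiteness properties. In our situation there is only one orbit, so the topology of $L$ is counted exactly once.
\end{remark}

The abelian stabilizers can be removed by the usual rebuilding of the Borel construction.

\begin{cit}[{\cite[Section~6.1]{geoghegan08}}]\label{cit:rebuild}
Let $Z$ be a cocompact $G$-CW complex in which the stabilizer of each $j$-cell has a finite classifying space of dimension at most $d-j$. Then there is a free cocompact $G$-CW complex $Y$ of dimension at most $d$, and a $G$-map $Y\to Z$ that is an ordinary homotopy equivalence.
\end{cit}

Next we choose $L$. Mapping tori were used in this way by Mather \cite{mather65}.

\begin{lemma}\label{lem:link}
Let $P$ be a finitely generated projective $\Z Q$-module. There is a simply connected flag complex $L$ as in Definition~\ref{def:twisted}, of dimension at most $3$, whose chain complex is $\Z Q$-homotopy equivalent to $D_*\oplus P[2]$. Here $D_*$ consists of finitely generated free modules in degrees $0,1,2$, and $P[2]$ is $P$ placed in degree $2$.
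\end{lemma}

\begin{proof}
Write $P$ as the image of an idempotent endomorphism $e$ of $(\Z Q)^k$. Let $E$ be the Cayley $2$-complex of a finite presentation of $Q$, and set $D_*=C_*(E)$. Form $E'$ by attaching $k$ two-spheres at each vertex of $E$, so that $C_*(E')=D_*\oplus(\Z Q)^k[2]$. By the Hurewicz Theorem there is a cellular $Q$-map $f\colon E'\to E'$ that is the identity on $E$ and induces $f_*=1\oplus e$ on chains.

The mapping torus $W$ of the induced self-map of $E'/Q$ is a finite complex of dimension at most $3$, with fundamental group $Q\times\langle z\rangle$. Its universal cover $\widetilde W$ is the bi-infinite mapping telescope of $f$. The homology of $\widetilde W$ is the direct limit of $H_*(E')$ under $f_*$, which is the image of this idempotent.

Map $C_*(\widetilde W)$ to $D_*\oplus P[2]$ by $f_*$ on each copy of $E'$, and by zero on the remaining cells. This is a chain map because $f_*^2=f_*$, and it is an isomorphism on homology. Both complexes are bounded and consist of projective $\Z Q$-modules, so it is a homotopy equivalence.

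Finally, replace $W$ by a homotopy equivalent finite simplicial complex of the same dimension. Let $L$ be the barycentric subdivision of its universal cover. Barycentric subdivisions are flag.
\end{proof}

\begin{theorem}[Realization]\label{thrm:realization}
Let $Q$ be finitely presented and let $P$ be a finitely generated projective $\Z Q$-module. Choose $L$ as in Lemma~\ref{lem:link}, and write $G=G_L=K\rtimes Q$. Then $G$ is finitely presented, and there is a contractible $G$-CW complex
\[
X=Y\cup_{G\times_QL}\big(G\times_Q\Cone(L)\big)
\]
with $Y$ free, cocompact, and of dimension at most $3$. Moreover:
\begin{enumerate}
\item The module $I=\ker(\Z[G/Q]\to\Z)$ is perfect, has projective dimension at most $3$, and satisfies $\chi(I)=\Ind[P]$.
\item If $Q$ is of type $\F$, then $G$ is of type $\FP$ and $\omega(G)=-\Ind[P]$.
\item If $Q$ is finite, then $K$ has a finite classifying space of dimension at most $3$.
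\item If $Q$ is cyclic of prime power order, then $\sw(K)=-\sw(P)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:orbits}(1) and Citation~\ref{cit:rebuild} give $Y$ and a $G$-map $\rho\colon Y\to B_+$ that is a homotopy equivalence. Since $L$ is a free $Q$-complex, there is a cellular $Q$-map $j\colon L\to Y$ with $\rho j$ equivariantly homotopic to the inclusion $L\to B_+$. Define $X$ by attaching the cones along $(g,x)\mapsto gj(x)$. By Lemma~\ref{lem:orbits}(2) and the gluing lemma, $X\simeq B$. So $X$ is contractible by Citation~\ref{cit:coset}.

Attaching cones on simply connected spaces does not change $\pi_0$ or $\pi_1$. Hence $Y$ is connected and simply connected, and $G=\pi_1(Y/G)$ is finitely presented.

(1) Let $S=G/Q$ be the set of cone points of $X$. The complex $C_*(X,S)$ consists of free $\Z G$-modules in degrees $0$ through $4$, and its only homology is $I$, in degree $1$. The surjection $C_1(X,S)\to C_0(X,S)$ splits, so $I$ has projective dimension at most $3$. There is an exact sequence
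\[
0\to C_*(Y)\to C_*(X,S)\to\Ind C_{*-1}(L)\to0.
\]
The outer terms are perfect, with Euler classes $0$ and $-\Ind[P]$. Thus $I$ is perfect, and $-\chi(I)=\chi(C_*(X,S))=-\Ind[P]$.

(2) Here $\Z[G/Q]$ is perfect with Euler class $0$. Apply (1) and the exact sequence $0\to I\to\Z[G/Q]\to\Z\to0$.

(3) The group $K$ acts freely on $X$, and simply transitively on $S$. So
\begin{equation}\label{eq:cone}
X/K=(Y/K)\cup_L\Cone(L)
\end{equation}
is a classifying space for $K$. The complex $Y/K$ is finite, because $K$ has finite index. The complex $L$ is simply connected, and its only reduced homology is a finitely generated free abelian group in degree $2$. So, forgetting the action, $L$ is homotopy equivalent to a finite wedge of $2$-spheres. Therefore $X/K$ is homotopy equivalent to $Y/K$ with finitely many $3$-cells attached.

(4) The decomposition \eqref{eq:cone} is $Q$-equivariant, and the action of $Q$ on $X/K$ induces the conjugation action on $H_*(K)$. By Observation~\ref{obs:vanishing},
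\[
\sw(K)=\sw(Y/K)+\sw(\Cone(L),L)=-\sw(L)=-\sw(P).\qedhere
\]
\end{proof}

\section{Vietoris--Rips complexes and type \texorpdfstring{$\F_*$}{F*}}\label{sec:rips}

After adding a free factor, it is easy to turn a finite classifying space into a Vietoris--Rips complex.

\begin{lemma}\label{lem:rips}
Suppose $K$ has a finite classifying space of dimension at most $d$. Then for some finitely generated free group $F$, the group $H=K*F$ has a finite generating set for which $\rips_1(H)$ is contractible and of dimension at most $d$.
\end{lemma}

\begin{proof}
Take a finite simplicial classifying space $Z$ of dimension at most $d$. After barycentric subdivision its universal cover $\widetilde Z$ is flag. Attach to $Z$ a cone on its vertex set. The result is homotopy equivalent to the wedge of $Z$ with finitely many circles, so it is a classifying space for a group $H=K*F$. Its universal cover consists of copies of $\widetilde Z$ and copies of the cone, joined in the pattern of a tree.

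Collapse each copy of the cone to a point. This gives a contractible, locally finite simplicial complex $\Omega$, made of copies of $\widetilde Z$ meeting at cut vertices. Every embedded cycle in its $1$-skeleton lies in a single copy of $\widetilde Z$, so $\Omega$ is flag.

The group $H$ acts simply transitively on the copies of the cone, and hence on the vertices of $\Omega$. Thus the $1$-skeleton of $\Omega$ is the Cayley graph of $H$ for a finite generating set, and $\Omega=\rips_1(H)$.
\end{proof}

\begin{theorem}\label{thrm:main}
Let $q$ be a prime power such that $\Z[e^{2\pi i/q}]$ is not a principal ideal domain. There is a torsion-free group $H$, with a finite generating set for which $\rips_1(H)$ is contractible and of dimension at most $3$, and a semidirect product $H\rtimes\Z/q$ that has no geometric action on any acyclic CW complex.
\end{theorem}

\begin{proof}
Let $Q=\Z/q$. By Lemma~\ref{lem:projective} there is a finitely generated projective $\Z Q$-module $P$ with $\sw(P)\ne0$. Theorem~\ref{thrm:realization} gives a group $K\rtimes Q$ with $\sw(K)\ne0$, where $K$ has a finite classifying space of dimension at most $3$.

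Let $H=K*F$ be as in Lemma~\ref{lem:rips}, and extend the action of $Q$ so that it is trivial on $F$. Then $H_*(H)$ is the direct sum of $H_*(K)$ and a trivial module in degree $1$, so $\sw(H)=\sw(K)\ne0$. The result follows from the Class Criterion.
\end{proof}

\begin{corollary}\label{cor:qi}
There are groups of type $\VF$ that are not of type $\F_*$. Neither of the following properties of a group $G$ passes to overgroups of index two, and so neither is a quasi-isometry invariant:
\begin{enumerate}
\item $G$ is of type $\F_*$;
\item $\rips_t(G)$ is contractible for some finite generating set and some $t<\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thrm:main} applies to $q=23$ by Example~\ref{ex:23}, which gives the first claim. It also applies to $q=64$, where the class number is $17$ \cite{washington97}. Consider the chain
\[
H<H\rtimes\Z/2<H\rtimes\Z/4<\dots<H\rtimes\Z/64.
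\]
The first group has both properties and the last has neither, so each property is lost at some step.
\end{proof}

\subsection{Classifying spaces for proper actions}

A model for $\EG G$ is a $G$-CW complex with finite stabilizers in which every finite subgroup has contractible fixed set. It is \emph{finitely dominated} if it is a retract, up to $G$-homotopy, of a cocompact $G$-CW complex. L\"uck \cite{lueck00} characterized the groups with a model of finite type in terms of their finite subgroups and normalizers. Our examples show that a further obstruction to cocompactness really occurs.

\begin{proposition}\label{prop:proper}
In Theorem~\ref{thrm:realization}, suppose that $Q$ is finite and $[P]\ne0$. Then $X$ is a finitely dominated model for $\EG G$, and $\EG(G\times\Z)$ has a cocompact model, but $\EG G$ does not. If $Q=\Z/q$ and $\sw(P)\ne0$, then $G\times\Z$ is of type $\F_*$ and $G$ is not.
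\end{proposition}

\begin{proof}
The action on $X$ is free away from the discrete set $S$ of cone points. By Smith theory an element of prime order $\ell$ has mod $\ell$ acyclic fixed set, so it fixes exactly one point. The same follows for every non-trivial element of finite order.

Let $E\ne1$ be a finite subgroup. Counting its non-trivial elements by their fixed points gives
\[
|E|-1=\sum_x|E|\,\big(1-1/|E_x|\big),
\]
where $x$ runs over representatives of the non-free $E$-orbits. Each term is at least $|E|/2$, so there is only one term, and then $E_x=E$. Thus $X^E$ is a point, and $X$ is a model for $\EG G$.

The model $X\times\R$ for $\EG(G\times\Z)$ is the double mapping cylinder of
\[
Y\times\R\longleftarrow G\times_Q(L\times\R)\longrightarrow (G/Q)\times\R .
\]
By Citation~\ref{cit:wall}, $(L/Q)\times S^1$ is homotopy equivalent to a finite complex. So $L\times\R$ can be replaced by a cocompact free $(Q\times\Z)$-complex, and we get a cocompact model. Its quotient by $\Z$ is $G$-homotopy equivalent to $X\times S^1$, and hence dominates $X$.

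Suppose $X'$ were a cocompact model for $\EG G$. Let $S'$ be its subcomplex of points with non-trivial stabilizer. The pairs $(X,S)$ and $(X',S')$ are $G$-homotopy equivalent, and $C_*(X',S')$ is a finite free complex. This gives $\Ind[P]=\chi(I)=0$, which is impossible since $Q$ is a retract of $G$.

The last claim now follows from Theorem~\ref{thrm:realization}(4) and the Class Criterion.
\end{proof}

\section{Application: Torsion-free groups}\label{sec:torsion_free}

We now take $Q$ to be of type $\F$. To produce quasi-isometric groups with different obstructions, we use a relative form of an argument of Papasoglu and Whyte for free products \cite{papasoglu02}.

\begin{lemma}\label{lem:amalgam}
Let $G_+$ and $G_-$ be finitely generated groups containing a finitely generated group $Q$, and let $F$ be free of rank $2$. For $a=1,2$, let $\Gamma_a$ be the amalgamated product over $Q$ of $Q\times F$, $G_-$, and $a$ copies of $G_+$. Then $\Gamma_1$ and $\Gamma_2$ are quasi-isometric.
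\end{lemma}

\begin{proof}
View $\Gamma_a$ as the fundamental group of a star of groups, with center $Q\times F$ and all edge groups $Q$. Fix finite generating sets for $Q\times F$ and $G_\pm$. Form a graph $\mathcal G_a$ with a vertex $(\gamma,v)$ for each $\gamma\in\Gamma_a$ and each vertex $v$ of the star. Join $(\gamma,v)$ to $(\gamma s,v)$ for each generator $s$ of the group at $v$. Also join $(\gamma,v)$ to $(\gamma,w)$ by a \emph{connecting edge} whenever $v$ and $w$ are adjacent. Then $\mathcal G_a$ is connected, and $\Gamma_a$ acts on it geometrically.

Deleting the connecting edges leaves \emph{pieces}, which are indexed by the vertices of the Bass--Serre tree. Each piece is a coset of a vertex group. A choice of representative $\gamma$ gives a \emph{chart} $g\mapsto\gamma g$ from the Cayley graph of that group to the piece.

A central piece with a chart has one neighbor for each $f\in F$ and each leaf of the star. We say this neighbor \emph{sits at $f$}. It has an induced chart, in which the connecting edges join $x\in Q\le G_\pm$ to $(x,f)\in Q\times F$. A leaf piece with a chart has one neighbor for each coset $gQ$.

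Since $F$ is non-amenable, there is a bijection $\beta\colon F\times\{1,2\}\to F$ with $d(\beta(f,i),f)$ bounded \cite{whyte99}. We match the pieces of $\mathcal G_2$ with those of $\mathcal G_1$, identifying matched pieces by charts. Start with a pair of central pieces and work outward using the following two rules.

Suppose two central pieces are matched. Match the $G_-$-pieces sitting at $f$ with each other. Match the $i$th $G_+$-piece sitting at $f$ with the $G_+$-piece sitting at $\beta(f,i)$. In both cases use the induced charts.

Suppose two leaf pieces are matched, with charts given by $\gamma\in\Gamma_2$ and $\gamma'\in\Gamma_1$. Set $f_0=1$ if they are $G_-$-pieces, and $f_0=\beta(1,i)$ if the first belongs to the $i$th copy of $G_+$. For each coset $gQ\ne Q$, match the corresponding central pieces using the charts given by $\gamma g$ and $\gamma'gf_0^{-1}$. In these charts the two leaf pieces sit at $1$ and $f_0$, so their identification agrees with the first rule.

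The result is a bijection of vertex sets that is an isomorphism on each piece. It takes the endpoints of a connecting edge to points at distance at most $1+\sup d(\beta(f,i),f)$, and so does its inverse. Hence it is bi-Lipschitz.
\end{proof}

\begin{theorem}\label{thrm:torsion_free}
The following are equivalent.
\begin{enumerate}
\item $\Kz(\Z Q)=0$ for every group $Q$ of type $\F$.
\item Every finitely presented group of type $\FP$ is of type $\F$.
\item Every finitely generated group of finite cohomological dimension that is quasi-isometric to a group of type $\F$ is of type $\F$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first two implications are standard. Assume (1), and let $G$ be finitely presented of type $\FP$. Then $G\times\Z$ is of type $\F$ and retracts to $G$, so $\Kz(\Z G)=0$. Hence $G$ is of type $\F$, which gives (2).

Assume (2). A group as in (3) is of type $\F_\infty$ by \cite{alonso94}. Having finite cohomological dimension, it is finitely presented of type $\FP$. This gives (3).

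Now suppose (1) fails for $Q$. Choose finitely generated projective modules $P_\pm$ with $[P_+]=-[P_-]\ne0$. Let $G_\pm$ be the groups given by Theorem~\ref{thrm:realization}, and form $\Gamma_1$ and $\Gamma_2$ as in Lemma~\ref{lem:amalgam}. These groups are finitely presented and quasi-isometric. They retract to $Q$, because each vertex group does.

The chain complex of the Bass--Serre tree gives an exact sequence
\[
0\to\Z[\Gamma_a/Q]^{a+1}\to\Z[\Gamma_a/(Q\times F)]\oplus\Z[\Gamma_a/G_-]\oplus\bigoplus_{i=1}^a\Z[\Gamma_a/G_+^{(i)}]\to\Z\to0,
\]
where the $G_+^{(i)}$ are the copies of $G_+$. The groups $Q$ and $Q\times F$ are of type $\F$. So Theorem~\ref{thrm:realization}(2) shows that $\Gamma_a$ is of type $\FP$, with
\[
\omega(\Gamma_a)=-\Ind\big([P_-]+a[P_+]\big)=(1-a)\Ind[P_+].
\]
Thus $\Gamma_1$ is of type $\F$, while $\Gamma_2$ has finite cohomological dimension and is not of type $\F$. So (3) fails.
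\end{proof}

\section{Application: Aspherical manifolds}\label{sec:manifolds}

The complex $X$ in Theorem~\ref{thrm:realization} fails to be cocompact only because of its cones. In this section we concentrate the obstruction at a non-smooth fixed point of an action on a manifold.

Throughout, $Q=\Z/23$ and $n=10$. Let $V=\mathbb C^5$, with the generator of $Q$ acting by $\zeta$. Suppose a group mapping to $Q$ acts freely and smoothly on a manifold. A \emph{$V$-framing} is an equivariant stable isomorphism from the tangent bundle to the product bundle with fiber $V$.

We will use the following part of Siebenmann's theory of tame ends.

\begin{cit}[{\cite[Chapters~III--V]{siebenmann65}, \cite{siebenmann70}}]\label{cit:end}
Let $\overline M$ be a connected infinite cyclic cover of a closed smooth $m$-manifold, $m\ge6$, and suppose $\overline M$ is homotopy equivalent to a finite complex. Then each end has arbitrarily small closed neighborhoods $A$ with the following properties. The set $A$ is a connected smooth submanifold with compact connected boundary. The maps $\pi_1(\partial A)\to\pi_1(A)\to\pi_1(\overline M)$ are isomorphisms. The module $H_i(\widetilde A,\partial\widetilde A)$ is zero for $i\ne m-2$, and is finitely generated projective for $i=m-2$.
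\end{cit}

\begin{lemma}\label{lem:wild}
There is a compact topological $n$-manifold $U$ with a $Q$-action, having an interior fixed point $u$, such that:
\begin{enumerate}
\item $U\setminus\{u\}$ is a smooth free $Q$-manifold with a $V$-framing;
\item $U$ and $\partial U$ are simply connected, and $(U,\partial U)$ is $(n-3)$-connected;
\item the only reduced homology of $U$ is $H_2(U)$, which is a finitely generated projective $\Z Q$-module, and $\sw(H_2(U))$ has order $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the module from Example~\ref{ex:23}. Write it as the image of an idempotent matrix $e$ on $T=(\Z Q)^k$. Let $M_0=(S(V)/Q)\times S^1$, where $S(V)$ is the unit sphere, so $\pi_1(M_0)=Q\times\langle z\rangle$. The matrix
\[
\tau=ze+(1-e)
\]
is invertible over the group ring. So there is a smooth $h$-cobordism $Z$ from $M_0$ to a manifold $M_1$, having $k$ handles of index $2$ and $k$ of index $3$, with boundary matrix $\tau$ \cite[Section~11]{milnor66}.

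The finite cover of $Z$ with fundamental group $\langle z\rangle$ is a product, by the $s$-cobordism theorem and $\operatorname{Wh}(\Z)=0$. Hence $\widetilde M_1\cong S^{n-1}\times\R$. The standard $V$-framing of $\widetilde M_0$ extends over $\widetilde Z$, so $\widetilde M_1$ is $V$-framed.

Each of $\widetilde M_0$, $\widetilde M_1$ and $\widetilde Z$ has two ends. Call the end toward which $z$ translates \emph{positive}. By a \emph{half} we mean a closed $Q$-invariant smooth submanifold with corners that contains a neighborhood of the positive end and misses a neighborhood of the other end. Any two halves contain a third in their interiors, and differ from it by compact smooth free $Q$-manifolds. So if one half has finitely generated homology then they all do, and by Observation~\ref{obs:vanishing} they have the same invariant $\sw$. We denote halves by a superscript $+$. Since $S(V)\times[0,\infty)$ is a half, $\sw(\widetilde M_0^+)=0$.

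We can build $\widetilde Z^+$ from a collar on $\widetilde M_0^+$. Attach the lifts of the $2$-handles with $z$-exponent at least $a$, and then the lifts of the $3$-handles with $z$-exponent at least $b$, where $b\gg a\gg0$. The relative chain complex is the injection
\[
\tau\colon z^bT[z]\to z^aT[z],
\]
in degrees $3$ and $2$. Its cokernel is an extension of a finitely generated free module by $T[z]/\tau T[z]\cong P$. Hence $\sw(\widetilde Z^+)=\sw(P)$.

Starting instead from $M_1$, the dual handles have indices $n-2$ and $n-1$. Up to sign their boundary matrix is the conjugate transpose $\tau^*=z^{-1}\big(e^*+z(1-e^*)\big)$. The same computation now yields $(1-e^*)T$ in the even degree $n-2$, and $e^*T\cong P^*$. Therefore $\sw(\widetilde Z^+)=\sw(\widetilde M_1^+)-\sw(P^*)$. By Example~\ref{ex:23},
\[
\sw(\widetilde M_1^+)=\sw(P)+\sw(P^*)=2[\mathfrak a],
\]
which has order $3$.

The infinite cyclic cover $\widetilde M_1/Q$ of $M_1$ is homotopy equivalent to a lens space. Apply Citation~\ref{cit:end} to its positive end. Then $\widetilde A$ is a half of $\widetilde M_1$. Let $U=\widetilde A\cup\{u\}$ be its one-point compactification. This is a manifold because $\widetilde M_1\cong S^{n-1}\times\R$, and (1) holds.

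Adding the point $u$ changes neither the fundamental group nor the relative homology in degrees at most $n-2$. This gives (2). By Poincar\'e--Lefschetz duality, $H^j(U)=0$ for $j\ge3$, and $H^2(U)\cong H_{n-2}(\widetilde A,\partial\widetilde A)$ is finitely generated projective. So the only reduced homology of $U$ is the dual module $H_2(U)$, which is also projective.

Finally, $H_*(U,\widetilde A)$ is a single copy of $\Z$. Thus $\sw(H_2(U))=\sw(U)=\sw(\widetilde A)=2[\mathfrak a]$.
\end{proof}

\begin{proposition}\label{prop:boundary}
There is a compact aspherical topological $n$-manifold $N$ with a $Q$-action, which is smooth and free near the non-empty boundary, such that $\sw(N)$ has order $3$.
\end{proposition}

\begin{proof}
Take $U$ from Lemma~\ref{lem:wild} and set $P'=H_2(U)$. Apply Theorem~\ref{thrm:realization} to a projective module of class $-[P']$. This gives $G=K\rtimes Q$ with $\chi(I)=-\Ind[P']$ and $\sw(K)=\sw(P')$.

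Start with the $G$-manifold $\widehat N=G\times_QU$, and let $S\cong G/Q$ be the orbit of $u$. We will make $\widehat N$ contractible by attaching finitely many free $G$-orbits of handles, of index at most $4$, to its boundary.

We first note that any element of $\pi_j(\widehat N)$ with $j\le3$ can be killed in this way. The pair $(\widehat N,\partial\widehat N)$ is $(n-5)$-connected, and attaching handles of index at most $4$ preserves this. So the element is represented in the boundary. By general position it is represented by a sphere that embeds in the $9$-manifold $\partial\widehat N/G$. The $V$-framing shows that the normal bundle of this sphere is stably trivial, and hence trivial. As usual below the middle dimension, the trivialization can be chosen so that the framing extends over the handle \cite[Section~6]{kervaire63}. It then extends equivariantly over the orbit of the handle, and the process can be repeated.

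Since $K$ is finitely presented and $\widehat N/K$ is a compact manifold, finitely many orbits of $1$-handles and $2$-handles make $\widehat N$ connected and simply connected. At the start, the singular chain complex of $(\widehat N,S)$ was quasi-isomorphic to $\Ind P'[2]$. Each orbit of $j$-handles adds a copy of $\Z G$ in degree $j$. So this complex is now quasi-isomorphic to a complex $D_2\to D_1$ of finitely generated modules, with $D_1$ free and $D_2$ the sum of $\Ind P'$ and a free module. Its cokernel is $H_1(\widehat N,S)=I$ and its kernel is $H_2(\widehat N)$.

Since $I$ is perfect, Schanuel's Lemma shows that $H_2(\widehat N)$ is finitely generated. Kill it using finitely many orbits of $3$-handles. The only remaining reduced homology fits into an exact sequence
\[
0\to H_3(\widehat N)\to D_3\to D_2\to D_1\to I\to0,
\]
with $D_3$ finitely generated free. As $I$ is perfect and has projective dimension at most $3$, the module $H_3(\widehat N)$ is finitely generated projective. Its class is
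\[
[D_3]-[D_2]+[D_1]-\chi(I)=-\Ind[P']+\Ind[P']=0.
\]
So it becomes free after we attach finitely many orbits of $3$-handles along null-homotopic spheres. Now attach $4$-handles along a basis. The result is simply connected and acyclic, hence contractible.

The group $K$ acts freely, properly and cocompactly on $\widehat N$. The quotient $N=\widehat N/K$ is the required manifold, since $\sw(N)=\sw(K)=\sw(P')$.
\end{proof}

\begin{theorem}\label{thrm:manifold}
There is a group acting properly discontinuously and cocompactly by homeomorphisms on $\R^{12}$ that is not of type $\F_*$. It contains the fundamental group of a closed aspherical manifold with index $23$.
\end{theorem}

\begin{proof}
Let $N$ be as in Proposition~\ref{prop:boundary}. Lift a smooth triangulation of $\partial N/Q$ and subdivide barycentrically. This gives a $Q$-invariant flag triangulation of $\partial N$, say with vertex set $J$. For $v\in J$ let $N_v$ be the closed star of $v$ in the next barycentric subdivision. Set
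\[
M=\big(N\times(\Z/2)^J\big)/\!\sim,
\]
where $(x,\varepsilon)\sim(x,\varepsilon')$ if $\varepsilon_v=\varepsilon'_v$ for all $v$ with $x\notin N_v$. This is Davis's reflection group trick, and $M$ is a closed aspherical manifold \cite[Section~11.1]{davis08}. The diagonal action of $Q$ descends to $M$.

The image $M'$ of $\partial N\times(\Z/2)^J$ is a finite simplicial $Q$-complex, so $\sw(M')=0$. Likewise $\sw(\partial N)=0$. By excision,
\[
H_*(M,M')\cong H_*(N,\partial N)\otimes_\Z\Z[(\Z/2)^J],
\]
with the diagonal action. The $Q$-set $(\Z/2)^J$ consists of $2^{|J|/23}$ fixed points and some free orbits. The free orbits contribute modules induced from the trivial subgroup. So Observation~\ref{obs:vanishing} gives $\sw(M)=2^{|J|/23}\sw(N)$, which has order $3$.

Let $\Sigma$ be a closed orientable surface of genus $2$, with the trivial action. By the K\"unneth formula, $\sw(M\times\Sigma)=-2\sw(M)\ne0$. The universal cover $\widetilde M\times\R^2$ is a contractible $12$-manifold that is simply connected at infinity. It is therefore homeomorphic to $\R^{12}$ \cite{siebenmann68}.

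The group of all lifts of elements of $Q$ acts on this cover properly discontinuously and cocompactly. It is an extension of the torsion-free group $\pi_1(M\times\Sigma)$ with quotient $Q$. By the Class Criterion it is not of type $\F_*$.
\end{proof}

\begin{remark}
The proof gives a homeomorphism of order $23$ of the closed aspherical manifold $M$. By Observation~\ref{obs:vanishing}, its action on homology is not induced by an action of $\Z/23$ on any finite CW complex. In particular it cannot be realized by a smooth or PL action of $\Z/23$ on any closed manifold homotopy equivalent to $M$.
\end{remark}

\end{document}
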